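# Ruelle bands and the Laplace spectrum: an Anosov manifold isospectral to a hyperbolic manifold is hyperbolic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed Riemannian manifold with Anosov geodesic flow, for instance a negatively curved one, has constant curvature if its Laplacian on functions has the same eigenvalues as that of a closed hyperbolic manifold. The dimension is arbitrary. Nothing is assumed about topology, pinching, or multiplicities of lengths. The proof rests on a sequence of new spectral invariants, the Liouville averages of the WKB coefficients of plane waves coming from infinity. We extract them from the wave trace with the band structure of the Ruelle spectrum established by Faure and Tsujii. Two of these invariants combine into a variance which vanishes in constant curvature.

*Mathematics Subject Classification:* 58J53, 37D40, 37C30, 53C24. *Keywords:* inverse spectral problem, Ruelle resonances, wave invariants, hyperbolic manifolds.

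## 1 Introduction

### 1.1 General context

Two discrete spectra are attached to a closed negatively curved manifold. The **Laplace spectrum** governs waves. The **Ruelle spectrum** governs the correlations of the geodesic flow. Both are tied to the closed geodesics by trace formulas.

The inverse spectral problem asks which geometric properties are *audible*, that is, determined by the Laplace eigenvalues with their multiplicities. The wave trace gives infinitely many numbers for each length of a closed geodesic. Each number, however, is a sum over all the geodesics of that length, and on an arithmetic manifold there can be exponentially many. For this reason, results based on wave invariants usually assume a simple length spectrum, which excludes the most symmetric examples.

In this paper we read these sums as the coefficients of a dynamical determinant. Its high frequency zeros form a vertical **band**, and the mean real part of the zeros is an average for the Liouville measure. Such averages are therefore audible, whatever the multiplicities.

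#### Related works

- Heat invariants detect constant curvature in dimensions $n\le5$ (Tanno [Ta], after Berger). Whether a manifold isospectral to a hyperbolic manifold must be hyperbolic is among the basic open questions listed by Zelditch [Z2, §1.1].
- Negatively curved metrics have no nontrivial isospectral deformations [GK, CS]. Hyperbolic metrics are determined by their spectrum among nearby metrics [Sh]. For recent local results on the length spectrum, see [DDMO].
- Besson, Courtois and Gallot [BCG] characterized hyperbolic metrics by their entropy. This raised the question of whether they are spectrally determined among the negatively curved metrics of the same manifold [Z2, Problem 4.3]. Multiplicities of lengths are the obstacle to hearing the entropy [Z2, Problem 4.2].
- Wave invariants go back to [DuG]. They were related to normal forms in [Gu, Z1] and to a monodromy operator in [SZ]. Their computation by differential equations for Taylor coefficients, used in Sections 2 and 3, follows Vattay and Rosenqvist [VR].
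- Faure and Tsujii [FT24] proved the band structure, a Weyl law and an ergodic concentration theorem for contact Anosov flows with smooth weights. These are our main tools. Lifting the flow to a bundle so that a Hölder weight becomes smooth is an idea of [CV, FT17]. The determinants of the lifted flow are provided by [DyG]. Subharmonic dependence on a potential was used to count resonances by Christiansen [Ch].
- Our last step is the rigidity of the bottom of the spectrum under a scalar curvature bound, due to Wang and Zhu [WZ1, WZ2] and to Bei and Cecchini [BC].

### 1.2 Setting of the paper

**Anosov manifolds.** Let $(N,g)$ be a smooth closed connected Riemannian manifold of dimension $n\ge2$, with universal cover $\tilde N$ and Laplacian $\Delta=\operatorname{div}\nabla$. We call $N$ an *Anosov manifold* if its geodesic flow $\phi^t$ on the unit tangent bundle $M=SN$ is Anosov. We write $X$ for the generator and $\langle f\rangle$ for the normalized Liouville average of $f$.

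We use the following classical facts [Kl, Kn]. There are no conjugate points, $\pi_1(N)$ is a hyperbolic group, and each nontrivial free homotopy class contains exactly one closed geodesic. The stable and unstable bundles are transverse to the vertical. Each weak unstable leaf in $S\tilde N$ is the graph of $v=\nabla b$, where $b\in C^\infty(\tilde N)$ is a Busemann function.

We use these graphs to let $\nabla$, $\operatorname{div}$ and $\Delta$ act along the leaves. A function on $M$ is *leafwise smooth* if all its derivatives along the leaves are continuous on $M$. Put
$$U=\operatorname{Hess}b|_{v^\perp},\qquad h=\Delta b=\operatorname{tr}U .$$

**Plane waves.** The formal expression $k=\exp(-zb+\sum_{j\ge0}z^{-j}S_j)$ solves $\Delta k=z^2k$ exactly when
$$v\cdot\nabla S_j=q_j,\qquad q_0=-\frac h2,\qquad 2q_{j+1}=\Delta S_j+\sum_{i+l=j}\nabla S_i\cdot\nabla S_l. \tag{1.1}$$
By Lemma 2.1, these equations determine unique leafwise smooth fields $\nabla S_j$ and functions $q_j$ on $M$. Define
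$$I_j(N)=\langle q_j\rangle,\qquad j\ge1 .$$

**Problem 1.1.** Is constant curvature audible among Anosov manifolds?

### 1.3 Main result: constant negative curvature is audible

> **Theorem 1.2 (Audibility of constant curvature).** Let $N_0$ be a closed manifold of constant curvature $-1$, of any dimension. Every Anosov manifold with the same Laplace spectrum as $N_0$ has constant curvature $-1$.

The proof is in Section 6.2. With Mostow rigidity, the theorem answers [Z2, Problem 4.3].

> **Corollary 1.3.** If moreover $n\ge3$ and the two fundamental groups are isomorphic, the two manifolds are isometric.

**Comments.**

- Theorem 1.2 assumes no topological relation between the manifolds. Its conclusion cannot be improved to an isometry, since non-isometric isospectral hyperbolic manifolds exist.
- The question remains open for metrics that are not Anosov.
- If $N_0$ is instead complex, quaternionic or Cayley hyperbolic, we obtain the conclusions of Theorem 1.5 below, but we do not prove local symmetry.

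### 1.4 Sketch of the proof

1. The full wave trace expansion at a closed geodesic $\gamma$ is the trace of a formal monodromy, a power series in $\hbar=1/z$. Its dominant eigenvalue is $\exp\sum_j\hbar^j\int_\gamma q_j$.
2. We truncate this series and treat $\hbar$ as a small parameter **independent of $z$**. This gives a dynamical determinant $\zeta(z,\hbar)$. Its Taylor expansion at $\hbar=0$ is audible up to a factor without zeros.
3. The weights $q_j$ are not smooth on $M$, but they are smooth on a bundle of jets. We show that the first band of [FT24] persists on this bundle.
4. By Harnack's inequality, the mean real part of the zeros is $\sum_{j\ge1}\hbar^jI_j$, and this identity can be differentiated in $\hbar$. Hence each $I_j$ is audible.
5. The number $2I_3-I_1^2$ is a variance. When it vanishes, the scalar curvature is constant and $\tilde N$ carries explicit positive eigenfunctions. This places $N$ in the equality case of [WZ2, BC].

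### 1.5 Other results

> **Theorem 1.4 (Audible Liouville averages).** Isospectral Anosov manifolds have the same $I_j$ for every $j\ge1$.

The proof is in Section 5.

> **Theorem 1.5 (Exact plane waves).** Every Anosov manifold satisfies
> $$I_1=-\tfrac12\langle|\nabla S_0|^2\rangle,\qquad 2I_3-I_1^2=\big\langle|\nabla S_1-I_1v|^2\big\rangle. \tag{1.2}$$
> Suppose that $2I_3=I_1^2$, and put $c=-2I_1$. Then on every leaf
> $$\Delta e^{S_0-zb}=(z^2-c)\,e^{S_0-zb}\qquad\text{for all }z\in\mathbb C. \tag{1.3}$$
> If moreover $n\ge3$, the scalar curvature is constant.

The proof is in Section 6.1. On a negatively curved locally symmetric space, $h$ is constant and $2I_3=I_1^2$. By Theorem 1.4, the same equality holds on every Anosov manifold isospectral to such a space.

### 1.6 Organization of the paper

The first part sets up the tools. Section 2 constructs the jet bundle, Section 3 writes the wave invariants as traces of a cocycle over it, and Section 4 proves the band structure there. The second part, Sections 5 and 6, proves the theorems. Appendix A contains a lemma on sums over zeros of holomorphic functions.

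## 2 Plane waves and their jets

Fix $\lambda\in(0,1]$ strictly smaller than a uniform hyperbolicity rate of $\phi^t$.

### 2.1 Calculus along the leaves

**Lemma 2.1.** For each leafwise smooth $q$ there is a unique leafwise smooth field which is a gradient $\nabla S$ on every leaf of $S\tilde N$ and satisfies $v\cdot\nabla S=q$. Moreover, every leafwise smooth field $Z$ tangent to the leaves satisfies
$$\langle\operatorname{div}Z+2\nabla S_0\cdot Z\rangle=0. \tag{2.1}$$

*Proof.* On the strong unstable leaf through $w_0$ put
$$S(w)=\int_0^\infty\big(q(\phi^{-t}w)-q(\phi^{-t}w_0)\big)\,dt,$$
and extend by $v\cdot\nabla S=q$. All leafwise derivatives converge exponentially, and the gradient does not depend on $w_0$. Two solutions differ by a continuous invariant linear form on the unstable bundle, and such a form vanishes.

For $q=-h$, the function $e^S$ is the classical density of the conditional measures of a smooth invariant measure on unstable leaves. The Liouville measure thus has conditionals $e^{2S_0}d\mathrm{vol}$. A partition of unity and the divergence theorem give (2.1). ∎

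### 2.2 The equations for Taylor coefficients

Let $E\to M$ be the bundle with fibre $E_w=w^\perp$. Along the geodesic of $w$ use Fermi coordinates $(t,y)$, with $y\in E$ transported in parallel. The Taylor coefficients in $y$ of the metric at time $t$ are smooth tensors on $M$, evaluated at $\phi^tw$. We have
$$\nabla b=(1+O(y^2))\,\partial_t+(Uy+O(y^2))\cdot\partial_y. \tag{2.2}$$

Let $\sigma_{j,k}$ be the homogeneous part of degree $k$ in $y$ of $S_j$, for $j\ge0$ and $k\ge1$. Let $\sigma_{-1,k}$ be that of $b$, for $k\ge2$. Order these variables first by $k+2j$, then by $j$.

The first variable is $\sigma_{-1,2}=\frac12Uy\cdot y$, which obeys the Riccati equation. For the others, the equation $|\nabla b|=1$, together with (1.1) and (2.2), gives
$$\dot\sigma_{j,k}=-(Uy\cdot\partial_y)\,\sigma_{j,k}+(\text{a polynomial in the preceding variables}). \tag{2.3}$$
The coefficients of the polynomial are smooth on $M$. Time derivatives of preceding variables have been eliminated by induction. In the same way, each $q_j$ is a polynomial $\hat q_j$ in finitely many of the variables.

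The variables with $k+2j\le K_1$ form a closed system. They define a smooth vector bundle $\mathcal J\to M$ and a vector field $\hat X$ on $\mathcal J$ which lifts $X$ and is polynomial on the fibres. The jets of the plane waves form a continuous invariant section $\sigma$ of $\mathcal J$.

Let $J(t)$ be the unstable Jacobi tensor, defined by $\dot J=UJ$ and $J(0)=1$. The equation $\dot f=-(Uy\cdot\partial_y)f$ is solved by $f(t)=f(0)\circ J(t)^{-1}$. In an adapted Euclidean norm on $E$, it contracts polynomials of degree $k$ at a rate larger than $k\lambda$. The fibre linearization of $\hat X$ along $\sigma$ is triangular with these diagonal blocks. Hence it contracts at a rate larger than $\lambda$.

**Remark 2.2 (Spherical waves).** The same system holds when $b$ is replaced by the distance $r$ from a point. The Hessian of $r$ converges exponentially to $U$, uniformly over all geodesics, because the vertical is transverse to the stable bundle. By induction in (2.3), a family of such solutions with bounded data at $r=1$ converges to $\sigma$ uniformly and exponentially.

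### 2.3 An invariant complex ball

Add to $\mathcal J$ a complementary bundle on which the flow is a strong linear contraction, so that $\mathcal J$ becomes trivial. Choose a smooth fibre metric adapted to the contraction along $\sigma$, and an orthonormal trivialization. Given a small $\delta>0$, choose a smooth section $\sigma_1$ such that $\sigma_1-\sigma$ and $X(\sigma_1-\sigma)$ are much smaller than $\delta$. Use the fibre coordinate $p$ centred at $\sigma_1$ and rescaled by $\delta$.

The flow now reads $\dot p=\Xi(\phi^tw,p)$, with $\Xi$ polynomial in $p$. On the closure of the **complex** unit ball $\mathbb B$ we have
$$\operatorname{Re}(\partial_p\Xi\,\xi,\xi)\le-\lambda|\xi|^2,\qquad|\Xi(w,0)|<\lambda/2 .$$
So $\Xi$ points strictly inward along $\partial\mathbb B$, and the fibre maps $\Phi_t(w,\cdot):\mathbb B\to\mathbb B$ are holomorphic and $e^{-\lambda t}$-Lipschitz.

A *weight* is a smooth function on $\mathcal J$ that is polynomial in $p$. A *contracting cocycle* is a linear cocycle $\mathcal C_t$ over $\hat X$, on a bundle pulled back from $M$, whose generator is smooth and polynomial in $p$, and which satisfies $\|\mathcal C_t\|\le Ce^{-\lambda t}$ along $\sigma$.

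## 3 Wave invariants as traces of a cocycle

### 3.1 The formal Green function

The heat coefficients $u_j(x,x')$ are smooth and symmetric on $\tilde N\times\tilde N$, since there is no cut locus. For $r=d(x,x')>0$, the kernel of $(z^2-\Delta)^{-1}$ has the formal expansion
$$
\begin{aligned}
G(x,x')&=\sum_ju_j\int_0^\infty(4\pi t)^{-n/2}t^je^{-r^2/4t-z^2t}\,dt\\
&=\frac1{2z}\Big(\frac z{2\pi}\Big)^{\frac{n-1}2}\exp\Big(-zr+\sum_{j\ge0}z^{-j}R_j(x,x')\Big).
\end{aligned}\tag{3.1}
$$
This is the Laplace transform of Hadamard's series for the forward wave kernel [Bé]. The $R_j$ are real and symmetric. In each variable they satisfy (1.1), with $r$ in place of $b$.

### 3.2 The monodromy of a closed geodesic

Closed geodesics are oriented and include iterates. Let $\gamma$ have length $T=T_\gamma$ and primitive length $T^\sharp_\gamma$. We also write $\gamma$ for a corresponding deck transformation. We choose $b$ with $\nabla b=\dot\gamma$ on its axis, so that $b\circ\gamma=b+T$. With $\hbar=1/z$,
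$$(z^2-\Delta)(e^{-zb}f)=ze^{-zb}Lf,\qquad L=2\nabla b+h-\hbar\Delta .$$

For a constant $\mu$, there is a unique factorization near the axis
$$L+\hbar\mu=Q_\mu\,(\partial_t-A_\mu). \tag{3.2}$$
Here $Q_\mu$ and $A_\mu$ are power series in $\hbar$ of differential operators, $A_\mu$ differentiates only in $y$, and the leading term of $Q_\mu$ is a nonvanishing function. The factorization is obtained order by order, by division with remainder in $\partial_t$.

Let $\mathcal M_\gamma(\hbar,\mu)$ be the evolution of $\partial_tf=A_\mu f$ from the slice $t=0$ to the slice $t=T$, the two slices being identified by $\gamma$. Each coefficient in $\hbar$ is a finite sum of operators
$$f\mapsto c\cdot(\partial^\alpha f)\circ\kappa,$$
where $\kappa$ is a contraction fixing $0$. We define the trace of such an operator as the sum of the traces of its diagonal blocks on homogeneous polynomials. This sum converges geometrically, and the resulting trace is cyclic.

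This trace equals the integral of the distribution kernel over the diagonal. Indeed, both numbers depend only on finite jets of $c$ and $\kappa$, so we may take these to be polynomials. For $f\mapsto c\cdot f(\kappa+\xi)$, both equal $c/\det(1-d\kappa)$ at the fixed point of $\kappa+\xi$, by [Ru]. It remains to apply $\partial_\xi^\alpha$ at $\xi=0$.

> **Proposition 3.1.** For every $T>0$, the Laplace spectrum determines the formal series
> $$\sum_{T_\gamma=T}\frac{T_\gamma^\sharp}{T}\operatorname{tr}\mathcal M_\gamma(\hbar,0).$$

*Proof.* **Step 1: the audible quantity.** The trace of the forward wave kernel is a locally finite sum over conjugacy classes. The identity contributes a smooth function for positive times. The class of $\gamma$ contributes a function which vanishes before $T_\gamma$ and is smooth from $T_\gamma$ on [DuG, Bé]. The Laplace transform of its one-sided Taylor series is
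$$\mathcal I_\gamma(z)=\frac{T^\sharp_\gamma}{T_\gamma}\int_{\tilde N/\gamma^{\mathbb Z}}G(\gamma x,x)\,dx,$$
computed by Laplace's method around the axis. So the singularity at $T$ determines $\sum_{T_\gamma=T}\mathcal I_\gamma$.

**Step 2: reduction to slices.** Let $y$ now label the gradient lines of $b$. For $x=(t,y)$ and $x'=(s,y')$ with $t>s$, consider the kernel
$$z\,e^{zb(x)}\,G(x,x')\,e^{-zb(x')}\,d\mathrm{vol}(x').$$
Its phase $d(x,x')-b(x)+b(x')$ is nonnegative and has a nondegenerate zero at $y'=y$. Laplace's method turns it into a series $D(t,s)$ of differential operators in $y$.

This series is the kernel of the forward inverse of $L$. To see this, solve the wave equation with source $\delta(\text{time}-b)f$ in two ways: with Hadamard's series, and with the transport equations.

Derivatives along $y=y'$ cost no power of $z$. The expansion may therefore be restricted to the graph of $\kappa$, which is transverse to $y=y'$. This gives
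$$e^{zT}\mathcal I_\gamma=\frac{T_\gamma^\sharp}T\int_0^T\operatorname{tr}\big(\hbar\,\gamma^*D(s+T,s)\big)\,ds. \tag{3.3}$$

**Step 3: differentiation of the factorization.** Put $\mathcal D=\partial_t-A_0$, and let a prime denote $\partial_\mu$ at $\mu=0$. From (3.2),
$$\hbar Q_0^{-1}=-A'+Q_0^{-1}Q'\mathcal D .$$
Write $Q_0^{-1}Q'=Y+\mathcal DY_1$, where $Y$ differentiates only in $y$. Then
$$\hbar Q_0^{-1}=-A'-[\mathcal D,Y]+\mathcal D\,(Y+Y_1\mathcal D).$$
In $\hbar L^{-1}=\mathcal D^{-1}\hbar Q_0^{-1}$, the last term gives a differential operator, which does not contribute for $t>s$. The integrand of (3.3) is thus
$$-\operatorname{tr}\big(\mathcal M_s(A'+[\mathcal D,Y])\big),$$
where $\mathcal M_s$ is the monodromy based at time $s$.

The commutator term equals $-\partial_s\operatorname{tr}(\mathcal M_sY)$ and integrates to zero. By Duhamel's formula, the other term integrates to $-\partial_\mu\operatorname{tr}\mathcal M_\gamma$.

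Finally, $e^{-zT}\operatorname{tr}\mathcal M_\gamma(1/z,\mu)$ depends only on $z^2+\mu$, as one sees by conjugating with $e^{(\sqrt{z^2+\mu}-z)b}$. Hence
$$\mathcal I_\gamma=-\frac{T_\gamma^\sharp}{T}\,\frac1{2z}\,\partial_z\Big(e^{-zT}\operatorname{tr}\mathcal M_\gamma(1/z,0)\Big).$$
The operator $\partial_z-T$ is injective on power series in $1/z$, so the proposition follows. ∎

### 3.3 Reduction to finite rank

**Lemma 3.2.** Fix $m\in\mathbb N$ and $\Lambda>0$. For $K_1$ large there is a cocycle $\mathcal C(\hbar)$, with generator polynomial in $\hbar$, which is contracting uniformly for small $\hbar\in\mathbb C$ and has the following property. The coefficients of $\hbar^0,\dots,\hbar^m$ in
$$\operatorname{tr}\mathcal M_\gamma(\hbar,0)-\exp\Big(\sum_{j=0}^m\hbar^j\int_\gamma q_j\Big)\big(1+\operatorname{tr}\mathcal C_\gamma(\hbar)\big)$$
are $O(e^{-\Lambda T_\gamma})$.

*Proof.* Conjugate $L$ by $e^S$, where $S=\sum_j\hbar^jS_j$. By (1.1), the result is $2\nabla b-2\hbar\nabla S-\hbar\Delta$, which annihilates constants. Also $S_j\circ\gamma=S_j+\int_\gamma q_j$.

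So $\operatorname{tr}\mathcal M_\gamma$ is $\exp(\sum_j\hbar^j\int_\gamma q_j)$ times the trace of the monodromy of an equation which, in Fermi coordinates, reads
$$\partial_tf=\sum_j\hbar^j\tilde A_jf,\qquad\tilde A_j1=0,\qquad\tilde A_0=-(Uy+O(y^2))\cdot\partial_y .$$
By Section 2.2, the Taylor coefficients of the $\tilde A_j$ are polynomials in the jets, with coefficients smooth on $M$.

Constants contribute $1$ to the trace. Let $\mathcal C(\hbar)$ be generated by the compression of $\sum_{j\le m}\hbar^j\tilde A_j$ to the degrees $1,\dots,K$. At $\hbar=0$ it is triangular and contracts at a rate larger than $\lambda$. This rate bound persists for small $\hbar$.

To estimate the error, expand the monodromy in a Dyson series around $-Uy\cdot\partial_y$. A term of order at most $m$ in $\hbar$ has at most $m$ factors from $\tilde A_1,\dots,\tilde A_m$. Only these factors can lower the degree, each by a bounded amount. A term contributing to the trace therefore has a bounded number of factors, and stays within a bounded distance of its initial degree $k$.

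In the Fock norms of the adapted metric, each factor is $O(k^C)$. The terms starting in degree $k$ thus contribute
$$O\big((1+T)^Ck^Ce^{-\lambda(k-C)T}\big).$$
The terms removed by the compression have $k\ge K-C$. Since $T$ is bounded below, it suffices to choose $K$ large, and then $K_1$ large enough to contain all the jets involved. ∎

## 4 Band spectrum on the jet bundle

Put $a=\lambda/4$.

### 4.1 Results on the base manifold

Let $P=X+V$ with $V\in C^\infty(M;\mathbb R)$. The stable Jacobian of $\phi^t$ is comparable to $e^{-\int_0^th}$. So if $|V-h/2|\le\epsilon<a$, the first band of $P$ in the sense of [FT24] lies in $|\operatorname{Re}z|\le\epsilon$. The other bands lie in $\operatorname{Re}z\le-\lambda+\epsilon$.

We use four facts from [FT24], numbered as in the arXiv version.

**(A) Weyl law and concentration** (Theorems 1.11 and 1.13). Suppose $|V-h/2|<a$. The number of resonances of $P$ with $\operatorname{Re}z\ge-2a$ and $0\le\operatorname{Im}z\le\Omega$ is $(c_0+o(1))\Omega^n$, where $c_0=\mathrm{Vol}(M)/(n(2\pi)^n)$. For each $\epsilon>0$, all but $o(\Omega^n)$ of them have real part within $\epsilon$ of $\langle V-h/2\rangle$.

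In the rest of Section 4, fix $V$ with $|V-h/2|<a/8$. The operator $P$ generates a strongly continuous group on the anisotropic Sobolev space $\mathcal H$, whose norm is $\|W\mathcal Tu\|_{L^2}$. We take the order of $W$ large.

**(B) Band projector** (Theorem 1.8 and Remark 1.9). There is a bounded projector $\Pi$, commuting with the group, such that for $t\ge0$
$$\|e^{tP}(1-\Pi)\|\le Ce^{-(\lambda-a/4)t},\qquad\|e^{-tP}\Pi\|\le Ce^{\lambda t},\qquad\|e^{\pm tP}\Pi\|_{\rm ess}\le Ce^{at/4}.$$
Here $\|\cdot\|_{\rm ess}$ is the norm modulo compact operators.

**(C) Decay away from the trapped set** (Theorem 4.6). Let $\eta_s,\eta_u$ be the stable and unstable components of a covector $\eta$. For each $t\ge0$ there is a set $\mathcal V\subset T^*M$, on which $|\eta_s|+|\eta_u|=O_t((1+|\eta|)^{1/2})$, such that
$$\|e^{tP}(1-\mathcal T^\dagger1_{\mathcal V}\mathcal T)\|\le Ce^{-2\lambda t}.$$

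**(D) Wave packets** (Sections 2.5 and 4.2; details in [FT23, §4]). In flow box charts, $\mathcal Tu(x,\eta)$ is the scalar product of a cutoff of $u$ with a wave packet. The packet is $e^{i\eta(\cdot-x)}$ times a profile centred at $x$, rescaled to size about $1$ along the flow and about $|\eta|^{-1/2}$ transversally. The profiles are bounded in the Schwartz space and converge to a fixed profile as $|\eta|\to\infty$.

The weight $W$ is temperate at the scale of the packets. Up to equivalence, it is a function of $(1+|\eta|)^{-1/2}(|\eta_s|,|\eta_u|)$ with Lipschitz logarithm.

By the Schur test, any bounded family of profiles defines a bounded transform $\mathcal H\to L^2(W^2)$ and a bounded synthesis operator $L^2(W^2)\to\mathcal H$. These operators are compact if the profiles tend to $0$ as $|\eta|\to\infty$.

**Lemma 4.1.** Let $M_f$ denote multiplication by $f\in C^\infty(M)$ on $\mathcal H$.

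1. Modulo compact operators, $f\mapsto M_f$ extends to a $*$-homomorphism on $C(M)$, and it commutes with $\Pi$.
2. For $\Omega\ge1$ let $A_\Omega=\Omega\int_0^{1/\Omega}e^{tP}dt$. For every $\epsilon>0$, the operator $A_\Omega\Pi$ is within $\epsilon$ of an operator of rank at most $C_\epsilon\Omega^C$.

*Proof.* (1) In a chart take $f=e^{ikx}$. By (D),
$$\mathcal T(fu)(x,\eta)=e^{ikx}\,\mathcal Tu(x,\eta-k),$$
up to a transform whose profiles tend to $0$. Also $W(x,\eta-k)/W(x,\eta)\to1$ as $|\eta|\to\infty$. So the contribution of this chart to $(fu,u')_{\mathcal H}-(u,\bar fu')_{\mathcal H}$ is a compact form, with norm polynomial in $k$.

By Fourier series, $M_f^*-M_{\bar f}$ is compact for every smooth $f$. Smooth square roots of $\sup|f|^2+\epsilon-|f|^2$ then give $\|M_f\|_{\rm ess}\le\sup|f|$, and the homomorphism extends to $C(M)$.

Next,
$$\Pi M_f(1-\Pi)=e^{-tP}\Pi\;M_{f\circ\phi^t}\;e^{tP}(1-\Pi).$$
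By (B), its essential norm is $O(e^{(a/2-\lambda)t})$ for all $t\ge0$, hence zero. The same argument applies to
$$(1-\Pi)M_f\Pi=(1-\Pi)e^{tP}\;M_{f\circ\phi^{-t}}\;e^{-tP}\Pi .$$

(2) Write $\Pi=e^{-tP}\Pi e^{tP}$. By (B) and (C), we can fix $\mathcal V$ so that $\Pi(1-\mathcal T^\dagger1_{\mathcal V}\mathcal T)$ is as small as we wish. Put $\omega=\eta(X)$ and split $\mathcal V$ at $|\omega|=\delta$.

The operator $P\mathcal T^\dagger-\mathcal T^\dagger i\omega$ is bounded by (D), and $\|A_\Omega P\|\le C\Omega$. So the part $|\omega|>\delta$ contributes $O(\Omega/\delta)$.

On the other part, $|\eta|=O(\delta)$. It therefore gives a Hilbert–Schmidt operator with Hilbert–Schmidt norm polynomial in $\delta$. Take $\delta$ to be a large multiple of $\Omega$. ∎

### 4.2 Determinants and their first band

Let $\mathcal U$ be the real part of $M\times\mathbb B$. The field $\hat X$ is transverse to $\partial\mathcal U$. Its trapped set is the graph of $\sigma$, which is hyperbolic. Its closed orbits are the lifts of the closed geodesics. We write $\hat{\mathcal P}_\gamma$ for their linearized Poincaré maps.

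For a weight $\psi$ and a cocycle $\mathcal C$, put
$$d_{\psi,\mathcal C}(z)=\exp\Big(-\sum_\gamma\frac{T^\sharp_\gamma}{T_\gamma}\,\frac{e^{-zT_\gamma+\int_\gamma\psi}\operatorname{tr}\mathcal C_\gamma}{|\det(1-\hat{\mathcal P}_\gamma)|}\Big).$$
Write $d_\psi$ when $\mathcal C=1$. The associated transfer operators are
$$\mathcal L_tu=e^{\int_0^t\psi}\,\mathcal C_t^{\top}\,u\circ e^{t\hat X}.$$

By [DyG, Theorems 1, 2 and 4], the Laplace transform of $\mathcal L_t$ continues meromorphically to $\mathbb C$ as an operator $C_c^\infty(\mathcal U)\to\mathcal D'(\mathcal U)$. The function $d_{\psi,\mathcal C}$ is entire, and its order at a point is the rank of the residue there. If the data are holomorphic in a parameter $s$, Hartogs' lemma shows that the determinant is jointly holomorphic in $(z,s)$.

> **Proposition 4.2 (Persistence of the first band).** Let $\psi$ be a weight with $|\psi\circ\sigma-h/2|<a/2$, and let $\mathcal C$ be a contracting cocycle.
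>
> 1. The zeros of $d_{\psi,\mathcal C}$ in $\operatorname{Re}z\ge-2a$ form a bounded set.
> 2. Outside a bounded set, the zeros of $d_\psi$ in $\operatorname{Re}z\ge-2a$ satisfy $|\operatorname{Re}z|\le a$. The number of those with $|z|\le\Omega$ is $O(\Omega^C)$.
>
> Both statements are locally uniform in a holomorphic parameter $s$.

*Proof.* Adding a complementary bundle with a contracting cocycle multiplies $d_{\psi,\mathcal C}$ by an entire function. We may therefore assume the bundle trivial.

**Step 1: a Hilbert space.** Let $\mathcal B$ be the Bergman space of square integrable holomorphic functions on $\mathbb B$, vector valued in case 1. On $\mathcal H\otimes\mathcal B$ we have
$$\mathcal L_t=M_{B_t}\,e^{tP},\qquad B_t(w)f=e^{\int_0^t(\psi-V)}\,\mathcal C_t^\top\,f\circ\Phi_t(w,\cdot).$$
By Fourier series, multiplication by a smooth operator valued function is bounded in terms of a fixed $C^k$ norm. For $t>0$, the operator $B_t(w)$ is compact, smooth in $(t,w)$ and holomorphic in $s$.

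For $t\le1$, the $w$-derivatives of $\Phi_t$ are $O(t)$, and $\Phi_t(\mathbb B)\subset(1-ct)\mathbb B$. Cauchy's estimates then bound the $w$-derivatives of $B_t$ uniformly. Smooth functions that are polynomial in $p$ are dense, so $\mathcal L_t$ is a semigroup which is strongly continuous in $(t,s)$. Call its generator $\mathbf P$.

By Lemma 4.1(1), the class of $M_B$ modulo compact operators is defined for every continuous function $B$ with values in the compact operators of $\mathcal B$. This class commutes with $\Pi$. For every bounded $Y$ on $\mathcal H$,
$$\|M_BY\|_{\rm ess}\le\sup\|B\|\cdot\|Y\|_{\rm ess}. \tag{4.1}$$

**Step 2: the essential spectrum.** In case 2, let $e(w)$ be the rank one idempotent sending $f$ to the constant function $f(\sigma(w))$. In case 1, put $e=0$. Let
$$\beta_t=\exp\int_0^t(\psi\circ\sigma-V),\qquad\text{so that}\qquad|\beta_t|\le e^{5a|t|/8}.$$
Every orbit in $M\times\mathbb B$ approaches $\sigma$ exponentially. Hence for $t\ge1$,
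$$eB_t=\beta_t\,e\circ\phi^t,\qquad\|B_t\|\le C|\beta_t|,\qquad\|B_t(1-e\circ\phi^t)\|\le C|\beta_t|e^{-\lambda t}.$$

Work modulo compact operators, and consider the idempotent $\pi=M_e\Pi$. We have $\pi\mathcal L_t=r_t$, where
$$r_t=M_{\beta_t\,e\circ\phi^t}\,e^{tP}\Pi .$$
This formula makes sense for all $t\in\mathbb R$. It defines a group with unit $\pi$, and $\|r_t\|_{\rm ess}\le Ce^{7a|t|/8}$. In particular $\pi\mathcal L_t(1-\pi)=0$.

Moreover,
$$\mathcal L_t(1-\pi)=M_{B_t}e^{tP}(1-\Pi)+M_{B_t(1-e\circ\phi^t)}e^{tP}\Pi$$
has essential norm $O(e^{-3at})$, by (B) and (4.1).

Thus $\mathcal L_1$ is triangular modulo compact operators. It follows that $\mathcal L_1-\tau$ is Fredholm on the set
$$\{e^{-3a}<|\tau|<e^{-7a/8}\}\cup\{|\tau|>e^{7a/8}\}. \tag{4.2}$$
In case 1 we may replace (4.2) by $\{|\tau|>e^{-3a}\}$.

**Step 3: discreteness.** Let $\theta$ be smooth, equal to $1$ on $[0,T]$ and to $0$ after $T+1$. Then
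$$(z-\mathbf P)\int_0^\infty\theta\,e^{-zt}\mathcal L_t\,dt=1+\int\theta'e^{-zt}\mathcal L_t\,dt .$$
Split the last integral using $\Pi$ and $1-\Pi$. The first part is compact: approximate $\theta'e^{-zt}B_t$ by step functions of $t$ and use Lemma 4.1(2). The second part has essential norm $O(e^{-(\operatorname{Re}z+3a)T})$.

Taking $T$ large, the analytic Fredholm theorem shows that the spectrum of $\mathbf P$ in $\operatorname{Re}z>-3a$ is discrete, with finite multiplicities.

For $\tau$ in (4.2), the kernels of $\mathcal L_1-\tau$ and of its adjoint are finite dimensional, and invariant under the semigroup and its adjoint respectively. They can be nonzero only if $\tau$ is the exponential of an eigenvalue of $\mathbf P$. There are countably many such $\tau$. By the analytic Fredholm theorem again, the spectrum of $\mathcal L_1$ in (4.2) is discrete.

It follows that the eigenvalues of $\mathbf P$ with real part in $[-2a,-a]\cup[a,\infty)$ are carried by a finite rank spectral projector of $\mathcal L_1$. In case 1 this holds for all real parts in $[-2a,\infty)$. Define this projector by circles that avoid the spectrum. It is then continuous in $s$, and the finite dimensional semigroups on its range are continuous in $(t,s)$. Their generators, and hence these eigenvalues, are locally bounded in $s$.

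**Step 4: counting.** Consider
$$\mathcal K=2\Omega\int_0^{1/(2\Omega)}\mathcal L_{T+t}\,dt=M_{B_T}e^{TP}A_{2\Omega}+O_T(1/\Omega).$$
An eigenvalue of $\mathbf P$ with $\operatorname{Re}z\ge-2a$ and $|z|\le\Omega$ gives an eigenvalue of $\mathcal K$ of modulus at least $\frac12e^{-2aT}$.

The part of $M_{B_T}e^{TP}A_{2\Omega}$ containing $1-\Pi$ is $O(e^{-3aT})$, up to an operator whose rank does not depend on $\Omega$. In the part containing $\Pi$, approximate $B_T$ by its composition with a finite rank projection of $\mathcal B$, and apply Lemma 4.1(2).

For $T$ large and fixed, and $\Omega$ large, we find that $\mathcal K$ is within $\frac14e^{-2aT}$ of an operator of rank $l=O(\Omega^C)$. Also $\|\mathcal K\|$ is bounded. Weyl's inequality between products of eigenvalues and of singular values bounds the number of eigenvalues in question by $O(l)$. The bound is locally uniform in $s$.

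**Step 5: return to the determinant.** For $u$ smooth and polynomial in $p$, and $u'\in C_c^\infty(\mathcal U)$, the Laplace transform of $\int\mathcal L_tu\cdot u'$ is a matrix element of the resolvent of $\mathbf P$. The forward orbit of the support of $u'$ stays in a compact subset of $\mathcal U$. So, after cutting off $u$, it is also a matrix element of the resolvent of [DyG].

Such functions $u$ are dense in $C^\infty(\mathcal U)$. The order of the determinant at a point of $\operatorname{Re}z>-3a$ is therefore at most the algebraic multiplicity of that point for $\mathbf P$. Steps 3 and 4 conclude the proof. ∎

## 5 Proof of Theorem 1.4 (audible Liouville averages)

### 5.1 The mean real part of the band

On the strip $|x|<\pi/2$, where $z=x+iy$, consider the positive harmonic function
$$H(z)=\operatorname{Re}\frac{e^{iz}}{1+ie^{iz}}=\frac{\cos x}{2(\cosh y-\sin x)}.$$
It satisfies $\int_{\mathbb R}H(x+iy)\,dy=\frac\pi2+x$. Put $H_\Omega(z)=\int_\Omega^{2\Omega}H(z-i\omega)\,d\omega$, and define
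$$\ell_\Omega(\psi)=\Omega^{-n}\sum H_\Omega(z).$$
The sum runs over the zeros of $d_\psi$ with $\operatorname{Re}z\ge-2a$ and $\operatorname{Im}z\ge\Omega_0$, counted with multiplicity. Here $\Omega_0$ is fixed and large. Since $H_\Omega=O(e^{-\Omega})$ on compact sets, the choice of $\Omega_0$ does not affect limits as $\Omega\to\infty$.

**Proposition 5.1.** Let $\psi$ be a real weight with $|\psi\circ\sigma-h/2|<a/4$. Then
$$\lim_{\Omega\to\infty}\ell_\Omega(\psi)=(2^n-1)\,c_0\Big(\frac\pi2+\langle\psi\circ\sigma-h/2\rangle\Big). \tag{5.1}$$

*Proof.* First consider a real function $V\in C^\infty(M)$ with $|V-h/2|<a/2$. The determinant of $X+V$ on $M$, whose zeros are its resonances, equals
$$\prod_k\big(d_{V,\,\wedge^k\partial_p\Phi}\big)^{(-1)^k}.$$
The cocycles with $k\ge1$ are contracting. By Proposition 4.2(1), the zeros of $d_V$ in $\operatorname{Re}z\ge-2a$ coincide with these resonances outside a bounded set. So (A) gives (5.1) for $V$.

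Now let $0<\epsilon<a/16$, and choose a real $V\in C^\infty(M)$ with $|V-\psi\circ\sigma|<\epsilon$. The weights
$$\psi_s=V+s(\psi-V),\qquad|s|\le R:=a/(8\epsilon),$$
satisfy the hypothesis of Proposition 4.2. Choose $\Omega_0$ uniformly on this closed disc. Let $\chi(y)$ be a smooth function rising from $0$ to $1$ on $[\Omega_0+1,\Omega_0+2]$.

The Laplacian of $\chi H_\Omega$ is $O(e^{-\Omega})$, and is supported where $y$ lies in this interval. With $\varrho$ as in Appendix A, both functions
$$\pm\chi H_\Omega+Ce^{-\Omega}\varrho$$
are therefore subharmonic. By Lemma A.1, their sums over the zeros of $d_{\psi_s}$ are subharmonic in $s$.

By the maximum principle, $s\mapsto\ell_\Omega(\psi_s)$ is within $o(1)$ of a nonnegative harmonic function on $|s|\le R$. Harnack's inequality gives
$$\frac{R-1}{R+1}\,\ell_\Omega(V)-o(1)\le\ell_\Omega(\psi)\le\frac{R+1}{R-1}\,\ell_\Omega(V)+o(1).$$
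Let $\Omega\to\infty$, and then $\epsilon\to0$. ∎

### 5.2 A determinant with an audible Taylor expansion

Fix $m$, and apply Lemma 3.2 with $\Lambda=h_{\rm top}+2$, where $h_{\rm top}$ is the topological entropy. Define
$$\zeta(z,\hbar)=\exp\Big(-\sum_\gamma\frac{T_\gamma^\sharp}{T_\gamma}\,e^{-zT_\gamma+\sum_{j=0}^m\hbar^j\int_\gamma q_j}\big(1+\operatorname{tr}\mathcal C_\gamma(\hbar)\big)\Big),$$
and introduce the weight
$$\psi_\hbar=-\hat q_0+\sum_{j=1}^m\hbar^j\hat q_j,\qquad\text{so that}\qquad\psi_\hbar\circ\sigma=\frac h2+\sum_{j=1}^m\hbar^jq_j .$$

Let $\mathcal E$ be the direct sum of $\partial_p\Phi$ and two copies of the cocycle generated by $-U$. It is contracting. The stable multipliers of a closed geodesic are the inverses of the unstable ones, so
$$|\det(1-\hat{\mathcal P}_\gamma)|=e^{\int_\gamma h}\det(1-\mathcal E_\gamma).$$
Expanding the last determinant in exterior powers gives
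$$\zeta(z,\hbar)=d_{\psi_\hbar}(z)\prod_{\mathcal C'}d_{\psi_\hbar,\mathcal C'}(z)^{\pm1}, \tag{5.2}$$
with finitely many contracting cocycles $\mathcal C'$. By Proposition 4.2(1), for small $\hbar$ the product over $\mathcal C'$ is holomorphic and nonzero in the region $\operatorname{Re}z>-2a$, $\operatorname{Im}z>\Omega_0$.

Now let $N_1,N_2$ be isospectral Anosov manifolds. They have the same dimension and volume, hence the same $c_0$. We use the same $\lambda$ and $\Omega_0$ for both. By Proposition 3.1 and Lemma 3.2,
$$\partial_\hbar^j\,\partial_z\log(\zeta_1/\zeta_2)\big|_{\hbar=0}\ \text{ is holomorphic in }\operatorname{Re}z>-1,\qquad0\le j\le m. \tag{5.3}$$
Indeed, after cancellation of the audible terms, the remaining Dirichlet series converges absolutely in this half-plane.

### 5.3 Comparison of the two bands

Adjust $\Omega_0$ so that, for small $\hbar$, neither determinant $d_{\psi_\hbar}$ vanishes near the half-line $\operatorname{Im}z=\Omega_0$, $\operatorname{Re}z\ge-2a$. For $\nu=1,2$ put
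$$F_\nu(\tau,\hbar)=\prod(1-\tau e^{iz}),$$
where the product runs over the zeros that enter $\ell_\Omega(\psi_\hbar)$ for $N_\nu$. By Proposition 4.2(2), this is an entire function of order zero in $\tau$, uniformly in $\hbar$.

It is also holomorphic in $\hbar$. To see this, let $s_k(\hbar)=\sum e^{ikz}$ for $k\ge1$. Lemma A.1 shows that $s_k$ and $\hbar s_k$ are both harmonic, so $s_k$ is holomorphic. The Taylor coefficients of $F_\nu$ in $\tau$ are polynomials in the $s_k$.

For $j\le m$ consider
$$\Theta_j(\tau)=\partial_\hbar^j\,\partial_\tau\log(F_1/F_2)\big|_{\hbar=0}.$$
Its only possible poles are the points $\tau=e^{-iz}$, where $z$ is one of the zeros above at $\hbar=0$. Near such a point, $F_\nu(e^{-iz},\hbar)/\zeta_\nu(z,\hbar)$ is holomorphic and nonzero, by (5.2). So (5.3) shows that $\Theta_j$ is entire. As a quotient of entire functions of order zero, it has order zero.

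On the ray $\tau=-ie^\omega$, the argument of $\tau e^{iz}$ is within $a$ of $-\pi/2$. Hence $\tau\partial_\tau\log F_\nu=O(\omega^C)$ as $\omega\to+\infty$, uniformly in $\hbar$. By Cauchy's estimates, $\Theta_j\to0$ along the ray. An entire function of order less than $1/2$ that is bounded on a ray is constant. Thus $\Theta_j=0$.

On the same ray,
$$\operatorname{Im}(\tau\partial_\tau\log F_\nu)=\sum H(z-i\omega).$$
Therefore, for each $\Omega$, the functions $\hbar\mapsto\ell_\Omega(\psi_\hbar)$ of the two manifolds are harmonic on a fixed disc, and have the same Taylor expansion at $0$ through order $m$.

These functions are nonnegative. By Proposition 5.1, for small real $\hbar$ they converge to
$$(2^n-1)\,c_0\Big(\frac\pi2+\sum_{j=1}^m\hbar^jI_j(N_\nu)\Big).$$
By Harnack's inequality they form a normal family, so their derivatives along the real axis converge too. We conclude that $I_j(N_1)=I_j(N_2)$ for $j\le m$. Since $m$ is arbitrary, Theorem 1.4 follows. ∎

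## 6 Proofs of Theorem 1.5 (exact plane waves) and Theorem 1.2 (constant curvature)

### 6.1 Proof of Theorem 1.5

**The variance.** Apply (2.1) to $Z=\nabla S_0$ and to $Z=\nabla S_2$. With (1.1), this gives
$$2I_1=\langle\Delta S_0+|\nabla S_0|^2\rangle=-\langle|\nabla S_0|^2\rangle,$$
$$2I_3=\langle\Delta S_2+2\nabla S_0\cdot\nabla S_2+|\nabla S_1|^2\rangle=\langle|\nabla S_1|^2\rangle .$$
Since $\langle v\cdot\nabla S_1\rangle=I_1$, we obtain (1.2).

Assume now that $2I_3=I_1^2$. By continuity, $\nabla S_1=-\frac c2v$ everywhere. Then
$$e^{-S_0}\Delta e^{S_0}=2q_1=-c .$$
Together with $h+2v\cdot\nabla S_0=0$, this proves (1.3). Moreover
$$2q_2=-\tfrac c2\,(h+2v\cdot\nabla S_0)=0,$$
so $\nabla S_2=0$ by the uniqueness in Lemma 2.1.

**A conserved flux.** Fix $x\in\tilde N$, and consider the functions $R_j(x,\cdot)$ of (3.1). The equations (1.1) imply that
$$e^{2R_0}(\nabla R_1-2R_2\nabla r)$$
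is divergence free away from $x$. The function $e^{-2R_0}$ is the volume density in polar coordinates. Hence the mean over unit vectors
$$\mathcal F(x)=\operatorname*{mean}_{w\in S_x\tilde N}\;(\partial_rR_1-2R_2)(x,\exp_xrw)$$
does not depend on $r$. We compute it at both ends.

**Small radius.** By the asymptotics of Bessel functions, the $j$-th integral in (3.1) equals
$$\frac{e^{-zr}}{2z}\Big(\frac z{2\pi r}\Big)^{\frac{n-1}2}\Big(\frac r{2z}\Big)^j\Big(1+\frac{m_j}{zr}+\frac{m_j(m_j-1)}{2z^2r^2}+\cdots\Big),\qquad m_j=\frac{(n-2-2j)^2-1}8 .$$
Put $u=u_1/u_0$, so that $u(x,x)=\mathrm{Scal}(x)/6$. Since $m_0-m_1=(n-3)/2$, taking logarithms gives
$$R_1=\frac{m_0}r+\frac{ru}2,\qquad R_2=-\frac{m_0}{2r^2}-\frac{n-3}4u+O(r^2).$$
Letting $r\to0$, we find
$$\mathcal F(x)=\frac{n-2}{12}\,\mathrm{Scal}(x). \tag{6.1}$$

**Large radius.** By Remark 2.2, $\partial_rR_1\to-c/2$ uniformly. By the same remark and $\nabla S_2=0$, the gradient of $R_2$ in its second variable is $O(e^{-\epsilon r})$ for some $\epsilon>0$. By symmetry, so is its gradient in the first variable.

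Let $\gamma_w$ be the geodesic of $w$. The limit of $R_2(\gamma_w(-s),\gamma_w(t))$ as $s,t\to+\infty$ then exists uniformly in $w$. It defines a continuous flow invariant function on $M$, hence a constant $c_2$.

Moving the first point from $\gamma_w(-s)$ to $\gamma_w(0)$ changes $R_2$ by $O(e^{-\epsilon t})$. So $R_2(x,x')\to c_2$ uniformly as $r\to\infty$, and
$$\mathcal F(x)=-\frac c2-2c_2 .$$
This does not depend on $x$. By (6.1), the scalar curvature is constant when $n\ge3$. ∎

### 6.2 Proof of Theorem 1.2

Let $\lambda_0(\tilde N)$ be the bottom of the spectrum of $-\Delta$ on $L^2(\tilde N)$. We use the following result. The inequality is from [WZ1]. The equality case is from [WZ2], and also from [BC].

> **Theorem 6.1 (Wang–Zhu; Bei–Cecchini).** Let $N$ be a closed oriented aspherical $n$-manifold whose fundamental group satisfies the strong Novikov conjecture. If $\mathrm{Scal}\ge-n(n-1)$, then $\lambda_0(\tilde N)\le(n-1)^2/4$. If equality holds, $N$ has constant curvature $-1$.

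Anosov manifolds are aspherical, and hyperbolic groups satisfy the strong Novikov conjecture. So this theorem applies to them, after passing to an oriented cover.

Let $N$ be an Anosov manifold isospectral to $N_0$. The case $n=2$ is contained in [Ta], so assume $n\ge3$, and put $\rho=(n-1)/2$.

On $N_0$ we have $S_0=-\rho b$ and $S_1=-\rho^2b/2$. Hence
$$I_1=-\rho^2/2,\qquad 2I_3=I_1^2 .$$
By Theorem 1.4, the same equalities hold on $N$. Theorem 1.5 thus applies with $c=\rho^2$, and has two consequences.

First, the scalar curvature of $N$ is constant. Its mean is determined by the first two heat invariants, so $\mathrm{Scal}=-n(n-1)$.

Second, taking $z=0$ in (1.3), the positive function $e^{S_0}$ on $\tilde N$ satisfies $-\Delta e^{S_0}=\rho^2e^{S_0}$. For real $f\in C_c^\infty(\tilde N)$, integration by parts gives
$$\int|\nabla f|^2-\rho^2\int f^2=\int|\nabla f-f\nabla S_0|^2\ge0 .$$
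So $\lambda_0(\tilde N)\ge(n-1)^2/4$.

Equality therefore holds in Theorem 6.1, and $N$ has constant curvature $-1$. ∎

## Appendix A. Sums over the zeros of a holomorphic family

Let $d(z,s)$ be holomorphic for $z=x+iy\in\mathbb C$ and $s$ in a disc, and let $0<a\le1/4$. Let $Z_s$ be the zeros of $d(\cdot,s)$ with $x\ge-2a$ and $y\ge\Omega_0$, counted with multiplicity. Assume that they lie in $|x|\le a$, and that their counting function has a polynomial bound uniform in $s$.

Put
$$k(y)=y_+^3e^{-y/2},\qquad\varrho(z)=(1+x^2)\,k(y-\Omega_0).$$
Since $k''\ge-k/8$, we have $\Delta\varrho\ge k(y-\Omega_0)$ for $|x|\le1/2$.

**Lemma A.1.** Let $u(z,s)$ be a real continuous function on $|x|\le1/2$ which vanishes for $y\le\Omega_0$ and is $O(e^{-y})$ uniformly in $s$. Let $c\ge0$, and assume that $u+c\varrho$ is plurisubharmonic near every $(z,s)$ with $z\in Z_s$. Then
$$s\longmapsto\sum_{z\in Z_s}(u+c\varrho)(z,s)$$
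is continuous and subharmonic.

*Proof.* Fix $\delta>0$. The function $u_\delta=u+(c+\delta)\varrho$ is at least $\delta\varrho/2$ for $y\ge y_1$, if $y_1>\Omega_0$ is large. Let $\chi(y)$ rise smoothly from $0$ to $1$ on $[y_1,y_1+1]$. For small $\epsilon>0$, the function $\delta\varrho-\epsilon\chi$ is subharmonic.

Define a function equal to $u_\delta$ for $y\le y_1$, and to $\max(u_\delta-\epsilon\chi,0)$ for $y\ge y_1$. It is plurisubharmonic near the zeros, and it vanishes outside a bounded range of $y$.

Locally in $s$, its sum over $Z_s$ is a sum over the roots of finitely many Weierstrass polynomials. This sum is therefore continuous and subharmonic. Let $\epsilon\to0$ and then $\delta\to0$. The polynomial bound on the zeros makes both limits uniform in $s$. ∎
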